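\documentclass[abstract=on,11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\bG}{\mathbf G}
\newcommand{\tG}{\widetilde{\mathbf G}}
\newcommand{\bL}{\mathbf L}
\newcommand{\KM}{\mathfrak G}
\newcommand{\QQ}{\mathbb Q}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Dyn}{Dyn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title{$2$-spherical twin buildings and their Tits indices}
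\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Delta$ be an irreducible $2$-spherical twin building of rank at least $3$ with infinite panels. If its rank $2$ residues come from algebraic groups, we show that $\Delta$ arises by Galois descent from a split Kac-Moody group, possibly of infinite rank, and we describe all such buildings by an index and an anisotropic kernel. In characteristic different from $2$ we also determine all other possibilities for $\Delta$. This gives a classification for every $2$-spherical diagram in that case.
\end{abstract}

\section{Introduction}

Two theorems of Tits describe the thick irreducible spherical buildings of higher rank. By \cite{Ti74} they belong to classical, algebraic or mixed groups, and by \cite{Ti66} a semisimple algebraic group is determined up to isogeny by its index and its anisotropic kernel. In \cite{Ti92} he proposed a classification programme for $2$-spherical twin buildings. Its uniqueness part is due to M\"uhlherr and Ronan \cite{MR95}: if a few small residues are excluded, such a building is determined by its \emph{foundation}, the system of rank $2$ residues through one chamber. What is left is to list the \emph{integrable} foundations, i.e.\ those which occur, and to identify the groups behind them.

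Lists are known for special residues and for special diagrams. M\"uhlherr treated the locally split and the locally finite case and developed fixed point constructions \cite{Mu99,MHab}. Wei\ss\ \cite{Wei} settled the simply laced case and found necessary conditions for the triangle with labels $4,4,3$. Wendlandt \cite{Wen} studied exceptional twin buildings of type $\tilde C_2$. Bischof \cite{Bi23} reduced integrability to rank $3$ for $3$-spherical diagrams and panels with at least $6$ chambers; there the rank $3$ residues are known from \cite{Ti74}. Starting from the other side, forms of a given Kac-Moody algebra or group are studied in \cite{BBBR,Re02}. In this paper we prove the analogues of both theorems of Tits for arbitrary $2$-spherical diagrams.

All twin buildings below are irreducible, $2$-spherical, of finite rank at least $3$, and have infinite panels. A Moufang polygon is \emph{algebraic} if it is the building of an absolutely simple algebraic group of relative rank $2$. A twin building or foundation is \emph{of algebraic type} if each of its polygons is algebraic or a mixed hexagon (these exist only in characteristic $3$). No common ground field is assumed.

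Our invariant is a \emph{Tits datum} (see Section \ref{sec:data}). It consists of an algebraically closed field $K$, a Dynkin diagram $I$ with black and white vertices on which $\Aut(K)$ acts with finitely many orbits, fields of definition for the vertices, and anisotropic groups for the black part. There are two essential conditions. The black vertices together with any two white orbits must span a diagram whose components are of finite type, and the Tits algebra attached to each white vertex must be split. A Tits datum $\T$ defines a semilinear action of $\Aut(K)$ on the split Kac-Moody group with diagram $I$, and descent produces a twin building $\Delta(\T)$. We prove the following (cf.\ Theorem \ref{thm:A}):

\medskip\noindent
\textbf{Theorem A:} The twin buildings of algebraic type are precisely the buildings $\Delta(\T)$. In characteristic different from $2$ and $3$, the map $\T\mapsto\Delta(\T)$ is a bijection on isomorphism classes.

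\medskip
Suppose that all polygons at some vertex of the Coxeter diagram are quadrangles defined by one anisotropic quadratic or skew-hermitian space, glued by the identity. Then this space may be replaced by a bigger anisotropic space, possibly of infinite dimension. Doing so at a (possibly empty) set of pairwise non-adjacent vertices gives an \emph{enlargement} (see Section \ref{sec:nonalg}). The classification reads as follows (cf.\ Theorem \ref{thm:B}):

\medskip\noindent
\textbf{Theorem B:} The twin buildings of characteristic different from $2$ are precisely
\begin{enumerate}[label=(\roman*)]
\item the enlargements of the buildings $\Delta(\T)$ with $\operatorname{char}K\neq2$;
\item the buildings of type $A_n$, $C_n$, $\tilde A_n$, $\tilde C_n$ of Example \ref{ex:classical}. They belong to linear and unitary groups over $D$ or over a skew Laurent polynomial ring $D[X,X^{-1}]$, where $D$ is a division ring of infinite dimension over its centre.
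\end{enumerate}

The idea behind Theorem A is to rebuild the absolute Dynkin diagram from the building. Each panel carries a group of relative rank one, and the anisotropic kernels of adjacent panels may share simple factors. We show that each of these factors is recognised by the way the torus of the twin building maps into it. The identifications are therefore consistent, and the local diagrams can be glued.

\medskip\noindent
\textbf{Remarks:}

\smallskip\noindent
1. We do not treat non-algebraic residues in characteristic $2$. If one panel is finite, then all are; for that case we refer to \cite{Mu99}.

\smallskip\noindent
2. If the residues are algebraic over number fields, then $K=\overline\QQ$ and $I$ is finite, so that we are dealing with ordinary almost split Kac-Moody groups. In general, infinite rank cannot be avoided. Consider a cycle in which one edge carries the quadrangle of the quasi-split group $\mathrm{PGU}_4$ of $\QQ(x)/\QQ(x^2)$ and the others carry planes over $\QQ(x)$, closed up by an isomorphism $\QQ(x)\cong\QQ(x^2)$. It is integrable by Theorem \ref{thm:coherent}. A finite component of $I$ would meet all orbits in equally many vertices because of the planes, and two of them in the ratio $2:1$ because of the quadrangle.

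\smallskip\noindent
3. Constructing twin buildings from coverings and fixed points is M\"uhlherr's idea \cite{Mu99,MHab}, and the torus is used to exclude foundations in \cite{Wei}. Our existence proofs rest on \cite[Theorem C]{Bi23}. Proposition \ref{prop:lift} adapts Tits' existence criterion, in the form given by Petrov and Stavrova \cite{PS11}. Lemma \ref{lem:infinite} is close to results on Jordan isomorphisms in \cite{Wei}.

\section{Preliminaries}

\begin{convention}
The Coxeter system $(W,S)$ is irreducible, $2$-spherical and of finite rank at least $3$. An \emph{edge} is a set $\{s,t\}\subseteq S$ with $m_{st}\geq3$. All panels are infinite. Isomorphisms preserve types and signs. Unexplained terminology is that of \cite{AB08,Bi23}.
\end{convention}

\subsection*{Foundations}

A \emph{Moufang foundation} $\F$ consists of a Moufang polygon $\Delta_J$ with a base chamber for each edge $J$, together with glueings. For each $s\in S$, these identify the $s$-panels of the base chambers with one pointed Moufang set $P_s$. The residues through a chamber in the positive half of a twin building $\Delta$ form a Moufang foundation. Up to isomorphism it is independent of the chamber and determines $\Delta$. Moreover, the root groups of $\Delta$ form an RGD-system (see \cite{MR95}, \cite[8.27, 8.47]{AB08} and \cite[Section 3]{Bi23}). The polygons of $\F$ all have the same characteristic, which we call the \emph{characteristic} of $\F$.

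We fix apartments of the $\Delta_J$ which contain the base chambers and are compatible with the glueings. Applying positive root groups of the polygons, one sees that $\Aut(\F)$ is transitive on these choices. We obtain opposite root groups $U_{\pm s}$ of $P_s$. For $1\neq u\in U_s$ let $m(u)\in U_{-s}uU_{-s}$ be the usual element interchanging them, and let $H_s$ be generated by all $m(u)m(v)$.

The \emph{Steinberg group} of $\Delta_J$ is presented by its root groups and their commutator relations. Let $\hat G=\hat G(\F)$ be the amalgam of these groups along the $U_{\pm s}$, with the additional relations that $U_{\pm s}$ commutes with $U_{\pm t}$ if $m_{st}=2$. Put $\hat B=\langle U_s,H_s\mid s\in S\rangle\leq\hat G$.

\begin{proposition}\label{prop:criterion}
The foundation $\F$ is integrable if and only if no $U_{-s}$ is mapped into $\hat B$. In this case no non-trivial element of $U_{-s}$ is mapped into $\hat B$, and the positive half of the twin building is $\hat G/\hat B$.
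\end{proposition}
\begin{proof}
If $\F$ is integrable, then $\hat G$ acts on the twin building. The base chamber is fixed by $\hat B$ and moved by $U_{-s}$.

For the converse, let $N_s$ be the kernel of the action of $U_s*U_{-s}$ on the polygons $\Delta_J$ with $s\in J$, and let $G_\F$ be the quotient of $\hat G$ by all $N_s$. We use \cite[Theorem C]{Bi23}: if the $U_{\pm s}$ inject into $G_\F$ and no $U_{-s}$ lies in the subgroup generated by the positive root groups, then $G_\F$ carries an RGD-system whose twin building has foundation $\F$.

The image of $N_s$ is central in the Steinberg groups at $s$, hence in $\hat G$. The image of $U_s*U_{-s}$ in such a Steinberg group acts $2$-transitively on $P_s$, with point stabiliser $U_sH_s$. This stabiliser contains the image of $N_s$. It is a maximal subgroup, so by hypothesis it is the preimage of $\hat B$. Hence $U_{-s}$ and its conjugate $U_s$ inject into $G_\F$. As the panels are infinite, every positive root group lies in $\langle U_t\mid t\in S\rangle$ (cf.\ \cite[Section 2]{Bi23}). Thus the quoted theorem applies, and the image of $\hat B$ is the positive Borel subgroup.
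\end{proof}

A \emph{realisation} of $\F$ is a homomorphism $\rho$ from $\hat G$ to some group with $\rho(U_{-s})\not\subseteq\rho(\hat B)$ for all $s$. If one exists, then $\F$ is integrable. The parabolic subgroup $\hat B\ker\rho$ contains no $U_{-s}$ and so equals $\hat B$. The positive half of the twin building is therefore $\rho(\hat G)/\rho(\hat B)$.

A \emph{subfoundation} of $\F$ is a Moufang foundation formed by subpolygons containing the chosen apartments, with the restricted glueings.

\begin{lemma}\label{lem:sub}
Subfoundations of integrable foundations are integrable. A Moufang foundation which is a directed union of integrable subfoundations is integrable.
\end{lemma}
\begin{proof}
If $\F'\subseteq\F$ and $\F$ is integrable, then $\hat G(\F')\to\hat G(\F)$ is a realisation. For a directed union, $\hat G$ and $\hat B$ are the direct limits of the corresponding groups of the subfoundations. If $1\neq u\in U_{-s}$ were mapped into $\hat B$, this would already happen in one of the subfoundations, contrary to Proposition \ref{prop:criterion}.
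\end{proof}

\subsection*{Algebraic groups}

A \emph{pair} $(k,G)$ consists of an infinite field $k$ and an absolutely simple adjoint $k$-group $G$. An isomorphism $(k,G)\to(k',G')$ consists of a field isomorphism $\varphi$ and a $k'$-isomorphism ${}^\varphi G\to G'$. An adjoint semisimple $k$-group is canonically a product of Weil restrictions $R_{k'/k}G'$, with $k'/k$ finite and separable and $(k',G')$ a pair. We call these pairs its \emph{factors}.

Let $G$ be isotropic and let $Z$ be the centraliser of a maximal split torus. The factors $(k_M,M)$ of the adjoint group of $Z$ are the \emph{kernel factors} of $G$. Each comes with a projection $\pi_M\colon Z(k)\to M(k_M)$. We write $G(k)^+$ for the subgroup generated by the root groups, and $Z^+=Z(k)\cap G(k)^+$.

\begin{theorem}[Borel-Tits]\label{thm:BT}
Let $(k,G)$ and $(k',G')$ be isotropic pairs. Every isomorphism $G(k)^+\to G'(k')^+$ is induced by a unique isomorphism of pairs, unless $k$ is perfect of characteristic $p$ and $G$ is split with a $p$-fold edge in its Dynkin diagram.
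\end{theorem}
\begin{proof}
By \cite[(A), 8.11]{BT73} it is induced by a unique field isomorphism and special isogeny. A non-central special isogeny requires a $p$-fold edge in characteristic $p$. Composing it with the isogeny of the inverse map gives a Frobenius isogeny, so uniqueness forces $k$ to be perfect. An isotropic group with a $p$-fold edge over a perfect field of characteristic $p$ is split.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $M,M'$ be kernel factors of an isotropic pair $(k,G)$. Then $\pi_M(Z^+)$ is Zariski dense in $M$. If $\theta\colon(k_M,M)\to(k_{M'},M')$ is an isomorphism with $\theta\pi_M=\pi_{M'}$ on $Z^+$, then $M$ and $M'$ are the same factor and $\theta=\id$.
\end{lemma}
\begin{proof}
The group $G(k)^+$ is dense in $G$ and meets the big cell $U^-ZU^+$ in $U^-(k)Z^+U^+(k)$. So $Z^+$ is dense in $Z$, which gives the first claim.

Each $z\in Z(k)$ normalises $Z^+$. Hence $\pi_{M'}(z)^{-1}\theta\pi_M(z)$ centralises $\pi_{M'}(Z^+)$ and is trivial. We apply this to the image in $Z(k)$ of $\tilde M(k_M)$, where $\tilde M$ is the simply connected cover. This image is killed by the projections to all other factors, but not by $\pi_M$. Thus $M=M'$, and $\theta$ fixes the image of $\tilde M(k_M)$ in $M$ pointwise.

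Let $\varphi$ be the field automorphism belonging to $\theta$ and let $k_0$ be its fixed field. Then $k_0$ contains all values on $\tilde M(k_M)$ of the non-constant function $\operatorname{tr}\circ\operatorname{Ad}$. Since $\tilde M$ is unirational \cite[18.2]{Bo91}, there is a non-constant $f\in k_M(x)$ with $f(a)\in k_0$ for almost all $a\in k_M$. It follows that $k_0$ is infinite, that $f\in k_0(x)$, and that $f(\varphi(a))=f(a)$ for almost all $a$.

Suppose $\varphi(a)\neq a$. The points $(b+ca,\,b+c\varphi(a))$ with $b,c\in k_0$ are then Zariski dense in the plane, and almost all of them satisfy $f(x)=f(y)$. This is impossible. So $\varphi=\id$, and $\theta=\id$ by density.
\end{proof}

\subsection*{Moufang polygons in characteristic different from $2$}

In this subsection the characteristic is not $2$. A division ring is \emph{large} if it has infinite dimension over its centre. A \emph{space} $(D,\sigma,V,\beta)$ consists of a division ring $D$ with involution $\sigma$ and an anisotropic form $\beta$ on a right vector space $V$. We require that $\beta$ is skew-hermitian if $\sigma\neq\id$, and that $\beta$ is symmetric and $V\neq0$ if $\sigma=\id$. Adding two hyperbolic planes gives a quadrangle $Q(D,\sigma,V,\beta)$. One vertex of its diagram is \emph{linear}: its panels are the projective lines of the totally isotropic planes. We call the other vertex \emph{polar}. Both vertices of a projective plane over $D$ are called linear.

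By \cite[Chapters 17 and 41]{TW02}, a non-algebraic Moufang polygon is one of the following:
\begin{enumerate}[label=(P\arabic*)]
\item a \emph{mixed hexagon}, with long root groups parametrised by $F$ and short ones by $E$, for fields $E^3\subsetneq F\subsetneq E$ of characteristic $3$;
\item a quadrangle $Q(D,\sigma,V,\beta)$ with $D$ not large and $\dim V=\infty$;
\item a \emph{large polygon}, i.e.\ a plane or a quadrangle $Q(D,\sigma,V,\beta)$ over a large $D$.
\end{enumerate}

Fix $1\neq\varepsilon\in Z(U_s)$ and let $\eta_u\in\Aut(U_s)$ be conjugation by $m(u)m(\varepsilon)^{-1}$. The $\eta_u$ with $u\in Z(U_s)$ induce the quadratic operators of a Jordan ring on $Z(U_s)$ with unit $\varepsilon$. This ring depends only on the Moufang set and on $\varepsilon$. In suitable coordinates we have the following \cite[Chapter 33]{TW02}.

At a linear vertex the Jordan ring is $D$, with $\eta_u(x)=uxu$. At a polar vertex with $\sigma=\id$, we have $U_s=V$ and obtain the Jordan algebra of the quadratic form. At a polar vertex with $\sigma\neq\id$ we have
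\[
U_s=\{(v,x)\in V\times D\mid x-x^\sigma=\beta(v,v)\},\qquad (v,x)(w,y)=(v+w,\,x+y+\beta(v,w)).
\]
Here $\varepsilon=(0,1)$ and $(v,x)^{-1}=(-v,-x^\sigma)$. The Jordan ring is $\Sym(D,\sigma)=\{x\mid x^\sigma=x\}$, and
\begin{equation}\label{eq:hua}
\eta_{(v,x)}(w,y)=\big((w-vx^{-1}\beta(v,w))x^\sigma,\ xyx^\sigma\big).
\end{equation}
In all other polygons the Jordan rings have finite dimension over their centres. The only other non-abelian root groups occur in the quadrangles of type $E_6,E_7,E_8$. There $U_s/Z(U_s)$ is a finite-dimensional vector space, on which the $\eta_u$ with $u\in Z(U_s)$ induce the non-zero scalars.

We also need three results on rings.
\begin{enumerate}[label=(J\arabic*)]
\item A Jordan homomorphism from a ring to a division ring is a homomorphism or an anti-homomorphism (Hua, Jacobson-Rickart \cite{JR50}).
\item If $D$ is large, then $D$ satisfies no polynomial identity. For each involution $\sigma$, the set $\Sym(D,\sigma)$ satisfies none either and generates $D$ (Kaplansky, Amitsur, Dieudonn\'e; see \cite{He76}).
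\item If $D$ and $D'$ are large, every Jordan isomorphism $\Sym(D,\sigma)\to\Sym(D',\sigma')$ extends to a ring isomorphism (\cite{Mc89}; see also \cite{BZ25}).
\end{enumerate}

\section{Tits data and their twin buildings}\label{sec:data}

\subsection*{Indices}

Let $K$ be an algebraically closed field and $\Gamma=\Aut(K)$. Subscripts on $\Gamma$ denote stabilisers. Consider a $\Gamma$-set $I$ with finitely many orbits, equipped with
\begin{itemize}
\item an invariant generalized Cartan matrix, which we view as a Dynkin diagram;
\item an invariant subset $I_0$ of \emph{black} vertices, the others being \emph{white};
\item infinite subfields $F_i\subseteq K$ $(i\in I)$ with $K/F_i$ algebraic, $F_{\gamma i}=\gamma F_i$ and $\Gamma_i=\Aut(K/F_i)$.
\end{itemize}
Let $K_i$ be the separable closure of $F_i$ in $K$. Let $S$ be the set of white orbits, and for $J\subseteq S$ let $I_J$ be the union of $I_0$ and the orbits in $J$. A \emph{block} is a connected component of some $I_J$ with $|J|\leq2$. We call these data an \emph{index} if the following hold:
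\begin{enumerate}[label=(I\arabic*)]
\item The graph $I/\Gamma$ is connected and $|S|\geq3$.
\item Each block $C$ is a finite Dynkin diagram of finite type. Either all $K_i$ with $i\in C$ are equal to one field $K_C$, or $C$ is \emph{mixed}: $\operatorname{char}K=3$, the block $C=\{i,j\}$ is white of type $G_2$ with $j$ short, and $F_j^3\subsetneq F_i\subsetneq F_j$.
\end{enumerate}
Each vertex then has finitely many neighbours. The \emph{type} of a block is the set of white orbits which it meets. The group $\Gamma$ is transitive on the blocks of a given non-empty type. We call $\{s,t\}\subseteq S$, $s\neq t$, an \emph{edge} if it is the type of a block. This makes $S$ a connected graph.

Let $C$ be a non-mixed block. Then $\Gamma_C$ acts through a finite group on the compositum of the $F_i$, $i\in C$. Let $k_C$ be the fixed field. Then $K_C$ is a separable closure of $k_C$, and $\Gamma_C=\operatorname{Gal}(K_C/k_C)$.

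\subsection*{Kernels}

A \emph{kernel} for an index assigns to each black block $B$ an anisotropic pair $(k_B,M_B)$ and a $\Gamma_B$-equivariant identification of its Dynkin diagram with $B$. These data are chosen for one block in each orbit and are transported by $\Gamma$ to the others.

Let $i$ be white. The black blocks adjacent to $i$ are permuted by $\Gamma_i$, so the product of their groups descends to a semisimple $F_i$-group $M_i$. Minus the simple root $\alpha_i$ restricts to a $\Gamma_i$-invariant dominant weight $\lambda_i$ of its simply connected cover. The kernel is \emph{admissible} if, for each white $i$, the Tits algebra of $\lambda_i$ is split. This means that the irreducible representation of highest weight $\lambda_i$ is defined over $F_i$ \cite{Ti71}.

A \emph{Tits datum} is an index together with an admissible kernel. An isomorphism of Tits data is an isomorphism of the fields $K$ together with compatible isomorphisms of the indices and the kernels.

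\subsection*{Forms}

For a block $C$ let $\bG_C$ be the pinned split adjoint group with diagram $C$, and let $\tG_C$ be its simply connected cover. Let $\bL_C$ be the standard Levi subgroup of type $C\cap I_0$, and let $\mathbf U_C^\pm$ be the unipotent radicals of the two standard opposite parabolic subgroups with this Levi subgroup. For a white vertex $i$ define $\bL_i$ in the same way from the diagram formed by $i$ and the adjacent black blocks $B\sim i$. The root $\alpha_i$ identifies the centre of $\bL_i$ with $\mathbb G_m$, so we have a central extension
\begin{equation}\label{eq:Li}
1\to\mathbb G_m\to\bL_i\to\textstyle\prod_{B\sim i}\bG_B\to1.
\end{equation}
The simple roots form a basis of the character group of an adjoint torus. Hence $\bL_C$ is the fibre product of the pull-backs of these extensions to $\prod_{B\subseteq C}\bG_B$, for the white $i\in C$.

Put $\bar L=\prod_B\bG_B(K_B)$, taken over all black blocks. Let $L$ be the group of all $(g_B)\in\bar L$ together with a lift of $(g_B)_{B\sim i}$ to $\bL_i(K_i)$ for each white $i$. Thus $L$ is the inverse limit of the groups $\bL_C(K_C)$ over the non-mixed blocks, and we have a central extension
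\[
1\to N\to L\to\bar L\to1,\qquad N=\textstyle\prod_{i\notin I_0}K_i^\times .
\]
The group $L$ acts on each $\tG_C(K)$, compatibly with inclusions of blocks; for mixed $C$ it acts by diagonal automorphisms. The rule $\gamma_*\colon x_{\pm i}(a)\mapsto x_{\pm\gamma i}(\gamma a)$ defines an action of $\Gamma$ on the family of these groups, and on $L$.

A \emph{form} is a cocycle $z\colon\Gamma\to L$ with the following two properties. Its components $\Gamma_C\to\bL_C(K_C)$ are continuous for all non-mixed blocks $C$. For black $B$, the twist of $\bG_B$ by $z$ is anisotropic over $k_B$. These twisted groups are the \emph{kernel of $z$}.

\begin{proposition}\label{prop:lift}
A kernel belongs to a form if and only if it is admissible. The form is then unique up to a coboundary.
\end{proposition}
\begin{proof}
Choose pinnings of all $M_B$ over $K_B$. The kernel becomes a cocycle $\bar z\colon\Gamma\to\bar L$ with continuous components. Other pinnings change it by the coboundary of an element of $\bar L$, and this element lifts to $L$.

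The lifts of $\bar z$ to $L$ are the splittings of an extension $1\to N\to E\to\Gamma\to1$. Choose a vertex $i$ in each white orbit. Then $N$ is the product of the modules coinduced from the $\Gamma_i$-modules $K_i^\times$. Restriction to $\Gamma_i$ and projection to $K_i^\times$ turn $E$ into an extension $E_i$. By Shapiro's lemma for abstract groups in degrees $1$ and $2$, the classes of splittings of $E$ correspond bijectively to the families of classes of splittings of the $E_i$.

A splitting of $E_i$ is a cocycle $\Gamma_i\to\bL_i(K_i)$ lifting the relevant components of $\bar z$. By the description of $\bL_C$ as a fibre product, a lift of $\bar z$ is a form exactly when all these cocycles are continuous. By the cocycle identity, continuity at $i$ implies continuity on the orbit of $i$.

The obstruction to a continuous lift through \eqref{eq:Li} lies in $\operatorname{Br}(F_i)$. The extension \eqref{eq:Li} is the push-out of the simply connected cover along the restriction of $-\lambda_i$ to the centre. So the obstruction is, up to sign, the class of the Tits algebra of $\lambda_i$ \cite[Theorem 1]{PS11}. If it vanishes, the continuous lifts form a single class by Hilbert's Theorem 90.
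\end{proof}

\subsection*{Descent}

Let $\T$ be a Tits datum and $z$ a corresponding form. Let $\KM$ be the direct limit of the simply connected split Kac-Moody groups over $K$ attached to the finite subdiagrams of $I$ \cite{Ti87}. It contains the groups $\tG_C(K)$. For a non-empty type $J$ put
\[
\Pi_J=\textstyle\prod_{C\text{ of type }J}\tG_C(K).
\]
Distinct factors commute in $\KM$, and each element of $\KM$ commutes with almost all of them. Hence $\Pi_J$ acts on $\KM$ by conjugation. If $J=\{s,t\}$ is an edge, then $\Pi_s,\Pi_t\leq\Pi_J$. Otherwise the actions of $\Pi_s$ and $\Pi_t$ commute.

We let $\gamma\in\Gamma$ act on all $\Pi_J$ by $z_\gamma\gamma_*$. This comes from an action on $\KM$, since each element of $L$ is the product of a diagonal automorphism and a conjugation by an element of $\prod_B\tG_B(K)$. Define $U_{\pm s}\leq\Pi_s$ as the group of $\Gamma$-fixed points in $\prod_{C\text{ of type }\{s\}}\mathbf U_C^\pm(K_C)$.

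Let $C$ be a block of non-empty type $J$. Projection identifies $\Pi_J^\Gamma$ with $\tG_C(K)^{\Gamma_C}$. If $C$ is not mixed, then $z$ defines $k_C$-forms of $\bG_C$ and $\tG_C$. The subgroups $\bL_C\mathbf U_C^\pm$ are minimal parabolic $k_C$-subgroups, because the kernel is anisotropic. As $\Gamma_C$ is transitive on $C\cap s$ for $s\in J$, the relative rank is $|J|$. The groups $U_{\pm s}$, $s\in J$, become the root groups of the simple relative roots and their opposites.

If $C=\{i,j\}$ is mixed, Hilbert's Theorem 90 shows that after a diagonal automorphism the groups $U_{\pm s}$, $s\in J$, become $x_{\pm i}(F_i)$ and $x_{\pm j}(F_j)$. These define a mixed hexagon.

Thus each edge $J$ has a Moufang polygon $\Delta_J$. Its $s$-panel is the Moufang set of conjugates of $U_s$ in $\langle U_s,U_{-s}\rangle$, which does not depend on $J$. We obtain a Moufang foundation $\F(\T)$ of algebraic type. By Proposition \ref{prop:lift} its isomorphism class depends only on $\T$.

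\begin{theorem}\label{thm:descent}
The action of the $U_{\pm s}$ on $\KM$ is a realisation of $\F(\T)$. In particular, $\F(\T)$ is the foundation of a twin building $\Delta(\T)$.
\end{theorem}
\begin{proof}
The Steinberg relations of an edge $J$ hold in $\Pi_J$, and root groups of non-adjacent vertices commute. So $\hat G$ acts on $\KM$. Let $\mathfrak P\leq\KM$ be the standard positive parabolic subgroup of type $I_0$. All components of elements of $U_s$ and $H_s$ lie in $\mathfrak P$, so $\hat B$ normalises $\mathfrak P$.

Let $1\neq u\in U_{-s}$ and let $C$ be a block of type $\{s\}$. Then $u$ acts on $\tG_C(K)$ as conjugation by its component $u_C\neq1$. The parabolic subgroup $\mathfrak P\cap\tG_C(K)$ is self-normalising and does not contain $u_C$. Hence $u$ does not normalise $\mathfrak P$.
\end{proof}

\section{Foundations of algebraic type}\label{sec:alg}

In this section $\F$ is a Moufang foundation of algebraic type, in any characteristic.

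\subsection*{Links}

For each edge $J$ with $\Delta_J$ algebraic, choose a pair $(k_J,G_J)$ with building $\Delta_J$. The apartment and the base chamber determine two opposite minimal parabolic subgroups; let $Z_J$ be their intersection. For $s\in J$, the adjoint group of the Levi subgroup of type $s$ has exactly one isotropic factor $(k_s,G_s)$. Its Moufang set is $P_s$. The panels of a mixed hexagon belong to $(F,\PGL_2)$ and $(E,\PGL_2)$. By Theorem \ref{thm:BT}, the pair $(k_s,G_s)$ is independent of $J$, up to a unique isomorphism inducing the glueing. Let $Z_s\leq G_s$ be the common normaliser of the two root groups.

By the \emph{kernel factors of $s$} we mean those of $G_s$. A vertex on a mixed edge has none. For an algebraic edge $J=\{s,t\}$, the kernel factors of $s$ are those kernel factors of $G_J$ whose diagrams are adjacent to $s$ in the index of $G_J$. Every kernel factor of $G_J$ comes from $s$ or from $t$. If it comes from both, we obtain an isomorphism from a kernel factor of $s$ to one of $t$. We call this isomorphism a \emph{link}.

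We call $\F$ \emph{coherent} if the following holds. Whenever $M\to M'$ and $M'\to M''$ are links between kernel factors of three distinct vertices, their composite is a link. In particular, the first and the third vertex must then be adjacent.

\begin{proposition}\label{prop:coherent}
If $\F$ is integrable, then it is coherent.
\end{proposition}
\begin{proof}
Let $H$ be the group of automorphisms of the twin building generated by all $H_u$, $u\in S$. It acts on each $\Delta_J$ and fixes the chosen apartment pointwise. Let $s$ be a vertex with a kernel factor $M$. If $u=s$ or $u$ is adjacent to $s$, then $H_u$ acts on $P_s$ through $Z_J(k_J)$ for an edge $J$ containing $s$ and $u$, and hence through $Z_s(k_s)$. Otherwise $H_u$ acts trivially on $P_s$. As $Z_s(k_s)$ is faithful on $P_s$, we get homomorphisms $H\to Z_s(k_s)$ and
\[
\pi_M\colon H\to M(k_M).
\]

We claim that each link $\theta\colon M\to M'$, along $J=\{s,t\}$ say, satisfies $\theta\pi_M=\pi_{M'}$ on all of $H$. Let $h\in H$. Since $G_J$ is not split, Theorem \ref{thm:BT} shows that $h$ acts on $\Delta_J$ through an automorphism $a$ of $(k_J,G_J)$. This automorphism preserves the root groups, so it induces automorphisms of $(k_s,G_s)$ and $(k_t,G_t)$. By the uniqueness in Theorem \ref{thm:BT}, these are the conjugations by the images of $h$ in $Z_s(k_s)$ and $Z_t(k_t)$. Therefore $a$ acts on the common kernel factor as conjugation by $\pi_M(h)$ and also as conjugation by $\pi_{M'}(h)$. The factor has trivial centre, and the claim follows.

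Now let $\theta\colon M\to M''$ be a composite of two links, where $M$ and $M''$ belong to distinct vertices $r$ and $t$. Then $\theta\pi_M=\pi_{M''}$. The image of $H_r$ in $Z_r(k_r)$ is $Z_r^+$, so $\pi_M(H_r)\neq1$ by Lemma \ref{lem:rigid}. Thus $H_r$ acts non-trivially on $P_t$, and $J=\{r,t\}$ is an edge. It is algebraic because $r$ has a kernel factor. The image of $\langle H_r,H_t\rangle$ in $G_J(k_J)$ is $Z_J^+$, and on this group $\pi_M$ and $\pi_{M''}$ are the projections to two kernel factors of $G_J$. By Lemma \ref{lem:rigid} these factors coincide and $\theta$ is the corresponding link.
\end{proof}

\subsection*{The index of a coherent foundation}

\begin{theorem}\label{thm:coherent}
For a Moufang foundation $\F$ of algebraic type, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\F$ is integrable.
\item $\F$ is coherent.
\item $\F\cong\F(\T)$ for a Tits datum $\T$.
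\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{prop:coherent} and Theorem \ref{thm:descent} it remains to deduce (iii) from (ii).

\emph{Step 1: local diagrams.} Let $K$ be an algebraic closure of one of the fields $k_s$. By an \emph{embedding} of a field $k$ we mean a homomorphism $\iota\colon k\to K$ with $K/\iota(k)$ algebraic. As the Coxeter diagram is connected, all fields under consideration have embeddings. The group $\Gamma=\Aut(K)$ permutes the embeddings of each field transitively. For a pair $(k,G)$ put
\[
\Dyn(G)=\textstyle\bigsqcup_\iota\,(\text{Dynkin diagram of }{}^\iota G).
\]
This is a $\Gamma$-set. A vertex $i$ has a field of definition $F_i$, finite and separable over $\iota(k)$, and $\Gamma_i=\Aut(K/F_i)$.

Over the separable closure of $\iota(k)$, a Weil restriction $R_{k'/k}G'$ becomes the product of the ${}^{\iota'}G'$ with $\iota'$ extending $\iota$. For an algebraic edge $J\ni s$ and a kernel factor $M$ of $s$, we therefore have equivariant inclusions
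\[
\Dyn(M)\subseteq\Dyn(G_s)\subseteq\Dyn(G_J).
\]
They preserve the Cartan integers and the fields $F_i$. Colour the vertices of kernel factors black. The remaining vertices of $\Dyn(G_s)$ form a single orbit, which we denote by $s$.

\emph{Step 2: glueing.} Let $I$ be the disjoint union of the $\Dyn(G_s)$, where $\Dyn(M)$ is identified with $\Dyn(M')$ along each link $M\to M'$. By coherence, the links and the identities are closed under composition, so no further identifications arise. Hence each $\Dyn(G_s)$ embeds in $I$. If $J=\{s,t\}$ is an algebraic edge, the union of $\Dyn(G_s)$ and $\Dyn(G_t)$ in $I$ is $\Dyn(G_J)$. For all other $s\neq t$ these two sets are disjoint.

For two vertices in some $\Dyn(G_s)$, take their Cartan integer from there. This is unambiguous, because links preserve diagrams. For white vertices in $s$ and $t$, with $J=\{s,t\}$ an algebraic edge, take it from $\Dyn(G_J)$. For a mixed hexagon with fields $F\subset E$, join each embedding of $E$ to its restriction to $F$ by a triple edge, with the former short. No other vertices are joined.

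A black vertex which is joined to a vertex of $\Dyn(G_s)$ lies in $\Dyn(G_s)$. It follows that the blocks of $I$ are the components of the diagrams $\Dyn(M)$, $\Dyn(G_s)$ and $\Dyn(G_J)$, together with the mixed blocks just introduced. So $I$ is an index. The kernel factors, identified along the links, form a kernel for it.

\emph{Step 3: the form.} Each non-mixed block $C$ is the diagram of one of the groups ${}^\iota M$, ${}^\iota G_s$, ${}^\iota G_J$, and this group splits over $K_C$. Choose a pinning for each black block. In each ${}^\iota G_s$ and ${}^\iota G_J$, these pinnings determine a maximal torus of ${}^\iota Z_s$ or ${}^\iota Z_J$, a Borel subgroup inside the positive parabolic subgroup, and root vectors for the black simple roots.

For each white vertex $i\in s$, choose a root vector over $K_i$ in the group ${}^\iota G_s$ whose diagram contains $i$. The root subgroups of this group are canonically root subgroups in the groups of the non-mixed blocks containing $i$. So all our groups are now compatibly pinned, and thereby identified with the $\bG_C$.

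An element $\gamma\in\Gamma$ induces semilinear isomorphisms ${}^\iota G\to{}^{\gamma\iota}G$. They act as $\gamma$ on the diagrams and respect both parabolic subgroups. Hence each of them is $\gamma_*$ followed by conjugation by a unique element of $\bL_{\gamma C}(K_{\gamma C})$. These elements are compatible with inclusions of blocks, so they define $z_\gamma\in L$. Then $z$ is a form, whose twisted groups are the given groups. Its kernel is admissible by Proposition \ref{prop:lift}, and we have obtained a Tits datum $\T$.

The root groups $U_{\pm s}$ of $\F$ are identified with those of $\F(\T)$ by $u\mapsto(\iota u)_\iota$. For an algebraic edge $J$, these maps are restrictions of the corresponding map on $G_J(k_J)$, so they extend to an isomorphism of polygons. For a mixed edge, they differ from the standard coordinates of the hexagon in $G_2(K)$ by a diagonal automorphism, and they extend as well. Thus $\F\cong\F(\T)$.
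\end{proof}

\section{The non-algebraic case}\label{sec:nonalg}

In this section $\F$ is a Moufang foundation of characteristic different from $2$. For each $s$ we fix an element $\varepsilon\in Z(U_s)$, $\varepsilon\neq1$, and use it in all polygons at $s$.

\begin{lemma}\label{lem:large}
If one polygon of $\F$ is large, then all are. In that case each vertex is linear in all of its polygons or polar in all of them.
\end{lemma}
\begin{proof}
The Jordan rings of a polygon which is not large are algebraic of bounded degree $n$ over a field. Writing $\{\cdot,\cdot,\cdot\}$ for the triple product, they satisfy
\[
\sum_\pi\operatorname{sgn}(\pi)\,\{x^{\pi(0)},y_0,\{x^{\pi(1)},y_1,\dots\{x^{\pi(n)},y_n,z\}\dots\}\}=0,
\]
where $\pi$ runs over the permutations of $\{0,\dots,n\}$. With $\{a,y,b\}=ayb+bya$ this is a non-zero associative polynomial, since the monomials ending in $z$ are distinct. By (J2) it does not vanish on the Jordan rings of a large polygon. The first claim follows by connectedness.

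If a vertex were both linear and polar, then (J1) would show that some $\Sym(D,\sigma)$, with $D$ large, is a subring. By (J2) we would get $\sigma=\id$, which is absurd.
\end{proof}

\subsection*{Enlargements}

We call $s$ a \emph{form vertex} with space $(D,\sigma,V,\beta)$ if the following holds. The ring $D$ is not large, $V\neq0$, and all polygons at $s$ are identified with $Q(D,\sigma,V,\beta)$ in such a way that $s$ is polar and the glueings at $s$ are the identity.

Choose a set of pairwise non-adjacent form vertices. At each of them, replace $(V,\beta)$ by an anisotropic space over $(D,\sigma)$ which contains it. This does not change the linear panels of the quadrangles, so the other glueings still make sense. We call the resulting Moufang foundation an \emph{enlargement} of $\F$, and we use the same word for twin buildings.

\begin{proposition}\label{prop:enlarge}
Every enlargement of an integrable foundation of algebraic type is integrable.
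\end{proposition}
\begin{proof}
By Lemma \ref{lem:sub} we may assume that the new spaces have finite dimension. The enlargement is then of algebraic type. For $Q(D,\sigma,V,\beta)$ with $0<\dim V<\infty$, the kernel factors come from the Levi subgroup $\GL_1(D)\times\GL_1(D)\times\mathrm U(V,\beta)$. Those of the linear vertex come from the first two groups, and those of the polar vertex from the last two. So there is no link if $D$ is commutative, and otherwise there is exactly one, given by the middle group $\PGL_1(D)$. This link does not depend on $V$. Nor does the identification of this factor between the polygons at a form vertex, which is the identity. Hence the enlargement is coherent, and Theorem \ref{thm:coherent} applies.
\end{proof}

\begin{lemma}\label{lem:infinite}
If $s$ is the polar vertex of a quadrangle $Q(D,\sigma,V,\beta)$ of type \textup{(P2)} in $\F$, then $s$ is a form vertex with this space.
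\end{lemma}
\begin{proof}
Let $\Delta'$ be another polygon at $s$. It is not large, by Lemma \ref{lem:large}.

Suppose $\sigma=\id$. The Jordan ring has infinite dimension over its centre $D$. So $\Delta'$ also belongs to a quadratic space of infinite dimension, with $s$ polar. Scale both forms to take the value $1$ at $\varepsilon$. The glueing is an isomorphism of Jordan rings, so it preserves centres and generic norms. It is thus a semilinear isometry, as required.

Suppose $\sigma\neq\id$. By \eqref{eq:hua}, $V=U_s/Z(U_s)$ is not finitely generated over the ring generated by the $\eta_u$ with $u\in Z(U_s)$. So $\Delta'=Q(D',\sigma',V',\beta')$ with $s$ polar, $\sigma'\neq\id$ and $\dim V'=\infty$. Write the glueing as
\[
u=(v,x)\mapsto u'=(\psi(v),x').
\]
Then $\psi\eta_u=\eta_{u'}\psi$ on $V$. The centre of the Jordan ring is $k=Z(D)\cap\Sym(D,\sigma)$, and $\eta_{(0,\lambda)}$ acts on $V$ as the scalar $\lambda\in k^\times$. Hence $\psi$ is semilinear over $k$.

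The elements $x$ with $(v,x)\in U_s$ span $D$ additively. Indeed, let $c=\beta(v,v)\neq0$. The span contains $\Sym(D,\sigma)$ and all $d^\sigma cd$. It therefore contains all $cd+d^\sigma c$, and $d=c^{-1}y$ gives $y-y^\sigma$ for arbitrary $y\in D$.

Modulo $k$-linear maps of finite rank, $\eta_{(v,x)}$ is right multiplication by $x^\sigma$. So the $\eta_u$ generate a copy of $D^{\mathrm{op}}$ modulo finite rank. Conjugation by $\psi$ now gives a ring isomorphism $\varphi\colon D\to D'$ with $\varphi(x^\sigma)=x'^{\sigma'}$ for all $u$. Replacing $u$ by $u^{-1}$ gives $\varphi(x)=x'$. Thus $\varphi$ respects the involutions, and $\beta'(\psi v,\psi v)=\varphi(\beta(v,v))$.

It remains to show that $\psi$ is $\varphi$-semilinear. Put
\[
V_1=\{w\in V\mid\psi(wd)=\psi(w)\varphi(d)\text{ for all }d\in D\}.
\]
This is a $D$-subspace. It has finite codimension, since it suffices to test $d$ in a $k$-basis. Choose $0\neq w\in V_1$. For $u=(v,x)\neq1$ let $g$ be the $D$-linear map $y\mapsto y-vx^{-1}\beta(v,y)$, and define $g'$ in the same way from $u'$. For $d\in D$ we have
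\[
\psi(g(w)d)=\psi\eta_u\big(wd(x^\sigma)^{-1}\big)=\eta_{u'}\big(\psi(w)\varphi(d)(x'^{\sigma'})^{-1}\big)=g'(\psi(w))\varphi(d).
\]
Hence $g(w)\in V_1$. So $v\in V_1$ whenever $\beta(v,w)\neq0$, and these vectors span $V$. By polarisation, $(\varphi,\psi)$ is an isomorphism of spaces, and it induces the glueing.
\end{proof}

\subsection*{Large division rings}

\begin{example}\label{ex:classical}
Let $D$ be large. The projective spaces over $D$, and the polar spaces obtained by adding hyperbolic planes to a space $(D,\sigma,V,\beta)$, give spherical twin buildings of type $A_n$ and $C_n$. For $\theta\in\Aut(D)$ let $\Lambda=D[X,X^{-1}]$ with $dX=X\theta(d)$.

\emph{Type $\tilde A_{n-1}$, $n\geq3$.} In $\GL_n(\Lambda)$ put $U_i=1+DE_{i,i+1}$ and $U_{-i}=1+DE_{i+1,i}$ for $1\leq i<n$. Put $U_n=1+DXE_{n,1}$ and $U_{-n}=1+X^{-1}DE_{1,n}$. These groups define a cycle of planes over $D$, in which one glueing is $\theta$ and the others are the identity. The $U_i$ and $H_i$ lie in the group of matrices in $\GL_n(D[X])$ which are upper triangular modulo $X$, and no $U_{-i}$ does. So we have a realisation.

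\emph{Type $\tilde C_n$, $n\geq2$.} Let $(D,\sigma,V,\beta)$ and $(D,\sigma',V',\beta')$ be spaces, and take $\theta(d)=(d^\sigma)^{\sigma'}$. Then $\sigma$ extends to an involution of $\Lambda$ fixing $X$. Consider the skew-hermitian $\Lambda$-module
\[
Y=\textstyle\bigoplus_{i=1}^n(e_i\Lambda\oplus f_i\Lambda)\perp(V\otimes_D\Lambda,\beta)\perp(V'\otimes_D\Lambda,X\beta'),
\]
where the $(e_i,f_i)$ are mutually orthogonal hyperbolic pairs. As a $D$-space, $Y$ is the direct sum of the terms of the sequence
\[
\dots,\ e_1D,\dots,e_nD,\ V,\ f_nD,\dots,f_1D,\ V',\ e_1XD,\dots,e_nXD,\ VX,\ \dots,
\]
which is periodic under multiplication by $X$. The segment $Y_1$ from $e_1D$ to $f_1D$ is a $\sigma$-skew-hermitian space of Witt index $n$. After multiplying the form by $X^{-1}$, the segment $Y_0$ from $f_nD$ to $e_nXD$ is a $\sigma'$-skew-hermitian space of Witt index $n$. Isometries of $Y_j$ extend $\Lambda$-linearly to $Y$, acting trivially on the orthogonal complement. The two unitary groups share the subgroup $\GL_n(D)$ acting on $\bigoplus f_iD$.

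For the flags given by the sequence, take the simple root groups $U_1,\dots,U_n$ of $\mathrm U(Y_1)$ and $U_{n-1},\dots,U_1,U_0$ of $\mathrm U(Y_0)$, together with their opposites. The groups at the vertices $0$ and $n$ commute, as they act on orthogonal summands. Any other two vertices lie in one of the two unitary groups. All $U_i$ and $H_i$ preserve every initial segment of the sequence, and the opposite root groups do not. So we have a realisation of a foundation of type $\tilde C_n$, whose ends are the quadrangles of the two given spaces.
\end{example}

\begin{proposition}\label{prop:large}
An integrable foundation with a large polygon belongs to one of the twin buildings of Example \ref{ex:classical}.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:large} all polygons are large. Let $H=\langle H_u\mid u\in S\rangle$ act on the twin building as before. We attach division rings, called \emph{sides}, to the vertices. They play the role of the kernel factors.

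A linear vertex $s$ has two sides, the rings of left and of right multiplications on $U_s=D$. By (J1) this unordered pair does not depend on the polygon. Each $H_u$, and hence each $h\in H$, acts on $U_s$ by maps $x\mapsto axb^{-1}$. So $h$ induces an inner automorphism $\pi_R(h)$ on each side $R$.

A polar vertex has the single side $R=D$, where $Z(U_s)=\Sym(D,\sigma)$. By (J2) and (J3), the ring with involution $(D,\sigma)$ does not depend on the polygon. Each $H_u$, and hence each $h\in H$, acts on $Z(U_s)$ by maps $y\mapsto byb^\sigma$. By (J2) the element $b$ is unique up to the centre, and we let $\pi_R(h)$ be conjugation by $b$.

The maps $\eta_u$ show that $\pi_R(H_s)\neq1$ for each side $R$ of $s$. If $s$ is linear, then $\pi_R(H_s)$ is the group of all inner automorphisms.

Let $J=\{s,t\}$ be an edge with $s$ linear. In the standard coordinates we have $U_s=D$ and $Z(U_t)\subseteq D$, with both elements $\varepsilon$ equal to $1$. The commutator of $x\in U_s$ and $y\in Z(U_t)$ has the component $\pm xy$ in an intermediate root group. The \emph{inner sides} of $J$ are the ring of right multiplications on $U_s$, and the ring of left multiplications on $U_t$ (or $D$, if $t$ is polar). There is an evident anti-isomorphism $\tau_J$ between them. If a vertex of $J$ has a second side $R$, then $\pi_R$ is trivial on the group $H_u$ of the other vertex of $J$.

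Let $h\in H$ act by $x\mapsto axb^{-1}$ on $U_s$ and by $y\mapsto b'yc$ on $Z(U_t)$, with $c=b'^\sigma$ if $t$ is polar. As $h$ acts on $\Delta_J$, the product $axb^{-1}b'yc$ depends only on $xy$. Comparing $(1,y)$ with $(y,1)$ shows that $b^{-1}b'$ commutes with $Z(U_t)$, so it is central. Hence $\tau_J$ is $H$-equivariant.

We claim that no side is inner for two edges. Suppose that a side $R$ of $s$ is inner for $\{r,s\}$ and $\{s,t\}$, where $r\neq t$. Let $R_r$ and $R_t$ be the other inner sides of these edges. By equivariance, $\pi_{R_t}(H_r)\neq1$ and $\pi_{R_r}(H_t)\neq1$. So $\{r,t\}$ is an edge with inner sides $R_r$ and $R_t$. The three maps $\tau_J$ compose to an anti-automorphism $\tau$ of $R$ which commutes with $\pi_R(H)$. One of $r,s$ is linear, so $\tau$ commutes with all inner automorphisms. This means that $\tau(a)a$ is central for all $a\in R$. Replacing $a$ by $1+a$, we see that $a+\tau(a)$ is central as well. Thus every element of $R$ is quadratic over the centre, contrary to (J2).

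Consequently a polar vertex has one neighbour and a linear vertex has at most two. The diagram is therefore $A_n$, $C_n$, $\tilde A_n$ or $\tilde C_n$. Number the vertices consecutively, ending with a polar vertex if there is one. For each edge whose first vertex is linear, use the above coordinates. A glueing between two such edges is an isomorphism or an anti-isomorphism by (J1). It is an isomorphism, because the two inner sides differ. Using these glueings we identify the coordinate rings with one ring $D$.

For $A_n$ and $C_n$ all glueings are now the identity, and we have the foundation of a projective or polar space. For a cycle, one glueing $\theta\in\Aut(D)$ remains. For $\tilde C_n$, let $Q(D,\sigma,V,\beta)$ be the last quadrangle. The remaining glueing, to the standard coordinates of the first quadrangle, is an anti-isomorphism, again because the inner sides differ. By transport of structure we may assume that the first quadrangle is $Q(D,\sigma',V',\beta')$ and that this glueing is $x\mapsto x^\sigma$. A diagonal automorphism changes it to $x\mapsto-x^\sigma$. This is the glueing in Example \ref{ex:classical}, where $U_1$ acts by $e_2\mapsto e_2+e_1x$ and $f_1\mapsto f_1-f_2x^\sigma$.
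\end{proof}

\section{Main results}

\begin{theorem}\label{thm:A}
A twin building is of algebraic type if and only if it is isomorphic to $\Delta(\T)$ for a Tits datum $\T$. The datum is unique up to isomorphism, provided that no residue is a mixed hexagon, a split quadrangle over a perfect field of characteristic $2$, or a split hexagon over a perfect field of characteristic $3$.
\end{theorem}
\begin{proof}
A twin building is determined by its foundation, so the first claim follows from Theorems \ref{thm:descent} and \ref{thm:coherent}.

For uniqueness, apply Steps 1 and 2 of the proof of Theorem \ref{thm:coherent} to $\F(\T)$. If $J$ is a vertex or an edge, we may take for $(k_J,G_J)$ the twisted group of a block $C$ of type $J$. The embeddings of $k_C$ correspond to $\Gamma/\Gamma_C$, so $\Dyn(G_J)$ is the union of the blocks of type $J$. By (I1), every black block lies in a block of some type $\{s\}$. If it lies in blocks of types $\{s\}$ and $\{t\}$ with $s\neq t$, then it lies in a block of type $\{s,t\}$ and gives a link. Hence the construction returns $\T$.

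An isomorphism $\F(\T)\to\F(\T')$ can be chosen to preserve the apartments. Under our proviso, Theorem \ref{thm:BT} shows that it induces unique, and hence compatible, isomorphisms of all pairs $(k_J,G_J)$ and $(k_s,G_s)$. Extending one of the field isomorphisms to the algebraic closures gives $\T\cong\T'$.
\end{proof}

In the polygons excluded by the proviso, the building does not determine which of the two roots is long.

\begin{theorem}\label{thm:B}
A twin building of characteristic different from $2$ is either an enlargement of some $\Delta(\T)$ or one of the buildings of Example \ref{ex:classical}, and not both. Conversely, every Tits datum of characteristic different from $2$, every enlargement of its foundation, and every choice of parameters in Example \ref{ex:classical} yields a twin building.
\end{theorem}
\begin{proof}
Existence follows from Theorem \ref{thm:descent}, Proposition \ref{prop:enlarge} and Example \ref{ex:classical}. By Lemma \ref{lem:large} and its proof, the two families are distinguished by the presence of a large polygon.

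Let $\F$ be the foundation of a twin building of characteristic different from $2$. If it has a large polygon, then Proposition \ref{prop:large} applies. Otherwise, let $S_\infty$ be the set of polar vertices of its quadrangles of type (P2). By Lemma \ref{lem:infinite}, each $s\in S_\infty$ is a form vertex. The neighbours of $s$ are linear vertices, whose root groups are abelian and whose Jordan rings have finite dimension over their centres. So no two vertices of $S_\infty$ are adjacent.

At each $s\in S_\infty$, replace $V$ by a non-zero subspace of finite dimension. This gives a subfoundation $\F_0$ of algebraic type, and $\F$ is an enlargement of $\F_0$. By Lemma \ref{lem:sub} the foundation $\F_0$ is integrable, and by Theorem \ref{thm:coherent} it is isomorphic to some $\F(\T)$.
\end{proof}

\end{document}
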